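\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\cg}{\mathcal G}
\newcommand{\hg}{\widehat{\mathcal G}}
\newcommand{\lie}{\mathfrak g}
\newcommand{\cl}{\mathcal L}
\newcommand{\ch}{\mathcal H}
\newcommand{\cf}{\mathcal F}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sections of transgression bundles and unitary representations of current groups in all dimensions}
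\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a closed oriented manifold $M$ of any dimension the line bundle transgressed from a multiplicative gerbe on a compact connected Lie group $G$ has a separable Hilbert space of sections, on which the corresponding extension of $C^\infty(M,G)$ acts faithfully and irreducibly. The same construction gives faithful continuous unitary representations of the Mickelsson--Faddeev group. We also prove that for semisimple $G$ the energy representation is irreducible in every dimension $\geq 2$, which settles the remaining case of surfaces.
\end{abstract}

\section*{Introduction}

A class in $H^4(BG,\mathbb Z)$, i.e.\@ a multiplicative gerbe on a compact Lie group $G$, transgresses to a central extension of the loop group and to a line bundle on the affine Grassmannian. The interest of this construction lies in its sections. At positive level they give irreducible unitary representations of the extended loop group (e.g.\@ \cite{PS86}), and these are the state spaces of the WZW model.

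Borisov and Kremnizer \cite{BK18} carry the geometric part of this picture to smooth manifolds of any dimension $k$. They transgress a multiplicative $(k-1)$-gerbe with an integrable connection around germs of punctures, obtain a factorizable line bundle on a smooth Beilinson--Drinfeld Grassmannian, and take its sections. They do not address the representation theoretic part: \emph{does transgression in higher dimensions lead to non-zero Hilbert spaces with an action of the current group?}

If we replace the germ of a puncture by a sphere around it, or by any closed $(k-1)$-manifold $M$, this becomes an old question. In this paper we show that \emph{the answer is positive for all multiplicative gerbes and in all dimensions}.

\subsubsection*{The Mickelsson--Faddeev problem}

The first case beyond loop groups is $\dim M=3$, $G=SU(m)$, $m\geq3$, with the class $c_3\in H^6(BG,\mathbb Z)$. The resulting extension of $C^\infty(M,G)$ is not central. Its kernel consists of functions of a connection $A$, and its Lie algebra cocycle is a multiple of
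\begin{equation}\label{MF}
\int_M{\rm tr}\big(A\wedge(dX\wedge dY-dY\wedge dX)\big).
\end{equation}
It was found by Faddeev \cite{Fa84} and Mickelsson \cite{Mi85} as the anomaly in the Gauss law, and the problem of representing it on a Hilbert space has been discussed ever since (e.g.\@ \cite{Mi89}). The results known to us point in the negative direction. Pickrell \cite{Pi89} proved that a universal extension, of which this one is a pullback, has no faithful unitary representation on a separable Hilbert space. A heuristic argument against unitary representations of (\ref{MF}) itself is given in \cite{La05}.

We prove that \emph{the Mickelsson--Faddeev group has a faithful, strongly continuous unitary representation on a separable Hilbert space, and this representation is a direct sum of irreducible ones}. The same holds for every extension that makes sense on fields of some finite smoothness (Theorems \ref{Existence} and \ref{Irreducibility}).

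\subsubsection*{Measures on groups of maps}

To integrate sections we need a measure. As $C^\infty(M,G)$ is not locally compact, it has no quasi-invariant probability measure, and one looks for a measure on a larger group of less smooth maps. For loops this was done in \cite{MM90}, \cite{Dr97}, and for groups of diffeomorphisms by Shavgulidze \cite{Sh97}.\footnote{Mere existence of a quasi-invariant measure on $C^r(M,G)$ should also be obtainable from Shavgulidze's measure on diffeomorphisms of $M\times G$, using an equivariant Borel retraction. We do not see how to get ergodicity, factorization or irreducibility in that way.}

Our measure is the law of an infinite \emph{ordered product} $g_1g_2g_3\cdots$ of independent random maps, each varying on a smaller scale than the one before. A smooth translation is absorbed into $g_1$, up to an error, which is absorbed into $g_2$, and so on. The errors decay faster than the factors do. This combines successive smoothing, as in the Nash--Moser method, with adapted shifts, as in the Cameron--Martin--Girsanov theorem. The result is an ergodic quasi-invariant measure on $C^r(M,G)$, for any $r$, whose class factorizes over disjoint balls (Theorem \ref{Measure}). For irreducibility we follow the strategy, used by Kosyak \cite{Ko18} for other groups, of recovering multiplication operators from translations.

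\subsubsection*{Energy representations}

The classical source of representations of current groups in higher dimensions is the energy representation (\cite{Is76}, \cite{GGV77}, \cite{AH78}). It has the factorization property exactly, and not just up to equivalence of measures. For semisimple $G$ it is reducible in dimension $1$ and irreducible in dimensions $\geq3$ (\cite{Is76}, \cite{GGV81}, \cite{AHT81}). On surfaces irreducibility was proved in \cite{AHT81}, \cite{Wa87} only when the roots are long enough for the chosen inner product. These proofs compare spectral measures of maps into a maximal torus, and this is where the condition enters. To our knowledge the remaining case has stayed open.\footnote{A proof for compact manifolds of all dimensions, by expanding an intertwiner in creation and annihilation operators, was proposed in \cite{Shi05}. That statement includes the circle, where the representation is reducible, and we do not use it.}

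We prove that \emph{the energy representation is irreducible in every dimension $\geq2$, with no condition on the roots} (Theorem \ref{Energy}). The proof uses two derivatives of the Berezin symbol \cite{Be72}, and it applies to projective versions as well. As a consequence each point of the Grassmannian of \cite{BK18} determines an irreducible representation, and we can tell when two points determine the same one.

\smallskip

We should say what is not proved. The sections in Section \ref{SectionSections} are square integrable rather than holomorphic, and they live on the current group, not on the Grassmannian. We make no claim about the spaces of sections defined in \cite{BK18}. Nor do we claim positivity of energy, which for projective representations is known to be an essentially one-dimensional phenomenon \cite{JN24}.

\bigskip

\underline{Plan of the paper:} Section \ref{SectionMeasures} constructs the measure. In Section \ref{SectionSections} we formulate the problem of representing transgressed extensions, solve it, and prove irreducibility. Section \ref{SectionEnergy}, which is independent of the first two, treats energy representations and the Grassmannian. The Appendix contains an approximation lemma.

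\medskip

\underline{Conventions:} $G\subseteq U(m)$ is a non-trivial compact connected Lie group with Lie algebra $\lie$ and centre $Z$, and $|\cdot|$ is the operator norm on matrices. In the first two sections $M$ is a closed Riemannian manifold of dimension $d\geq1$, $r\geq1$ is an arbitrary fixed integer, and
\[
\cg:=C^\infty(M,G),\qquad \cg_r:=C^r(M,G).
\]
Both are Polish groups, and $\cg$ is dense in $\cg_r$. For a measure $\lambda$ on $\cg_r$ we write $h\lambda$ for its image under left translation by $h$, and $\|\lambda\|$ for the total variation norm. Inner products are linear in the second variable.

\tableofcontents

\section{Random products and quasi-invariant measures}\label{SectionMeasures}

\subsection{Definition of the random product}

We put $b:=r+d+2$. For a smooth matrix valued function $u$ on $M$ and $0<\eps\leq1$ let
\[
\|u\|_\eps:=\sum_{l=0}^{b}\frac{\eps^l}{l!}\sup|\nabla^lu|,
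\]
where the supremum is over all points and all unit tangent vectors. This norm is submultiplicative, and it increases with $\eps$. The following standard fact is proved in the Appendix.

\begin{lemma}\label{Approximation}
There are $C>0$ and $\eps_*\in(0,1)$ s.t.\@ for each $\eps\leq\eps_*$ we can choose a finite family of functions $\varphi_a\in C^\infty(M,\lie)$, points $y_a\in M$, and real linear functionals $c_a$ on $C^\infty(M,\lie)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\varphi_a$ is supported in the ball $B(y_a,\eps)$. A ball of radius $R\geq\eps$ contains $y_a$ for at most $C(R/\eps)^d$ indices $a$.
\item $\|\sum_at_a\varphi_a\|_\eps\leq C\max_a|t_a|$ for all real $t_a$.
\item $|c_a(u)|\leq C\|u\|_\eps$, and $c_a(u)=0$ if $y_a\notin\supp u$.
\item The operator $\Pi_\eps u:=\sum_ac_a(u)\varphi_a$ satisfies $\|u-\Pi_\eps u\|_\eps\leq C(\eps/\eps')^b\|u\|_{\eps'}$ for $\eps\leq\eps'\leq1$.
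\end{enumerate}
\end{lemma}

Let $\theta\leq\min(\eps_*,\frac12)$ be a small positive number, to be fixed in the proof of Lemma \ref{Absorption}. For $j\geq0$ we define the scales and the amplitudes
\[
\eps_j:=\theta^j,\qquad \delta_j:=\theta^b\eps_j^{\,r+1/2}.
\]
For $j\geq1$ we write $\varphi_{j,a}$ for the functions given by Lemma \ref{Approximation} at the scale $\eps_j$.

We add one more ingredient, which is needed only for irreducibility. Fix countable dense subsets $M_0\subset M$ and $\lie_0\subset\lie\setminus0$, and choose a sequence $(x_j,v_j)\in M\times\lie$ s.t.
\begin{itemize}
\item $|v_j|\leq j$, and $v_j=0$ unless $j$ is a power of $2$,
\item each element of $M_0\times\lie_0$ occurs infinitely often.
\end{itemize}
Let $\psi_j$ be a real bump function supported in the open ball $B(x_j,\eps_j)$, with $\psi_j(x_j)=1$ and $\|\psi_j\|_{\eps_j}\leq C$.

\begin{definition}\label{Product}
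Let $t_{j,a}$, $s_j$ ($j\geq1$) be independent random variables, uniformly distributed on $[-1,1]$. Those with a given $j$ are {\it the variables of level $j$}. We put
\[
X_j:=\delta_j\Big(\sum_at_{j,a}\varphi_{j,a}+s_j\psi_jv_j\Big),\qquad g_j:=e^{X_j}\in\cg.
\]
For $n\geq0$ we denote by $\mu_n$ the law of the ordered product $g_{n+1}g_{n+2}\cdots\in\cg_r$.
\end{definition}

With constants independent of $j$ and $\theta$ we have
\begin{equation}\label{SizeX}
\|X_j\|_{\eps_j}\leq C(1+|v_j|)\delta_j\leq C'\theta^b.
\end{equation}
In particular $\|X_j\|_{C^r}\leq C(1+j)\theta^{j/2}$. Hence the product converges in $\cg_r$, uniformly in the variables.

\subsection{Absorbing a translation}

The power series $\log(e^{-X-P}e^Re^X)-(R-P)$ in non-commuting variables has no terms of degree $\leq1$, and it vanishes when $P=R=0$. Therefore in any Banach algebra, for $X,P,R$ in a ball of some universal radius,
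\begin{equation}\label{BCH}
\big\|\log(e^{-X-P}e^Re^X)-(R-P)\big\|\leq C\big(\|P\|+\|R\|\big)\big(\|X\|+\|P\|+\|R\|\big).
\end{equation}
If $X,P,R$ take values in $\lie$, so does the logarithm. Everything in the first two sections rests on the following estimate.

\begin{lemma}\label{Absorption}
If $\theta$ is small enough, there is $C_1$ with the following property. Let $n\geq0$, and let $\rho\in C^\infty(M,\lie)$ be supported in a union of $K$ balls of radius $\eps_n$, with $\|\rho\|_{\eps_n}\leq\theta^b$. Then
\[
\|e^\rho\mu_n-\mu_n\|\leq C_1K\,\frac{\|\rho\|_{\eps_n}}{\delta_n}.
\]
\end{lemma}

\begin{proof}
We put $\rho_n:=\rho$, and for $j>n$ we define $X_j'$ and $\rho_j$ by
\[
X'_j:=X_j+\Pi_{\eps_j}\rho_{j-1},\qquad e^{\rho_{j-1}}e^{X_j}=e^{X'_j}e^{\rho_j}.
\]
Suppose that $\|\rho_{j-1}\|_{\eps_{j-1}}\leq\theta^b$. By Lemma \ref{Approximation}(b),(c) we have $\|\Pi_{\eps_j}\rho_{j-1}\|_{\eps_j}\leq C\|\rho_{j-1}\|_{\eps_{j-1}}$. So for small $\theta$ we can apply (\ref{BCH}) in the norm $\|\cdot\|_{\eps_j}$. Together with (\ref{SizeX}) and Lemma \ref{Approximation}(d) it gives
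\[
\|\rho_j\|_{\eps_j}\leq\|\rho_{j-1}-\Pi_{\eps_j}\rho_{j-1}\|_{\eps_j}+C\theta^b\|\rho_{j-1}\|_{\eps_{j-1}}\leq C_0\theta^b\|\rho_{j-1}\|_{\eps_{j-1}},
\]
where $C_0$ does not depend on $\theta$. We fix $\theta$ s.t.\@ also $C_0\theta\leq1$. By induction all $\rho_j$ are defined, and
\begin{equation}\label{Decay}
\|\rho_j\|_{\eps_j}\leq\theta^{(b-1)(j-n)}\|\rho\|_{\eps_n}.
\end{equation}
From now on constants may depend on $\theta$.

The function $X'_j$ is obtained from $X_j$ by shifting each $t_{j,a}$ by $c_a(\rho_{j-1})/\delta_j$. The support of $\rho_j$ lies within distance $\eps_j$ of that of $\rho_{j-1}$, and hence within distance $\eps_n$ of $\supp\rho$. Therefore at most $CK\theta^{-d(j-n)}$ variables of level $j$ are shifted. By (\ref{Decay}) the sum of the absolute values of all shifts at level $j$ is at most
\[
\sigma_j:=CK\,\theta^{(b-1-d-r-1/2)(j-n)}\,\frac{\|\rho\|_{\eps_n}}{\delta_n}=CK\,\theta^{(j-n)/2}\,\frac{\|\rho\|_{\eps_n}}{\delta_n}.
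\]

Shifting the uniform distribution on $[-1,1]$ by $\sigma$ changes it by at most $|\sigma|$ in norm. The shifts at level $j$ depend only on the variables of lower levels. So, conditionally on those, the law of the shifted variables of level $j$ is within $\sigma_j$ of the uniform one. Replacing one level at a time, we see that the joint law of the shifted variables, up to any finite level, is within $\sum_j\sigma_j$ of the original law. Then the same is true for the law of all the variables.

Finally $e^\rho e^{X_{n+1}}\cdots e^{X_j}=e^{X'_{n+1}}\cdots e^{X'_j}e^{\rho_j}$, and $\rho_j\to0$ uniformly. Thus $e^\rho g_{n+1}g_{n+2}\cdots$ is the product of Def.\@ \ref{Product}, evaluated at the shifted variables. Taking images of measures does not increase the norm, and the lemma follows.
\end{proof}

Since $\|he^\rho\mu_n-h\mu_n\|=\|e^\rho\mu_n-\mu_n\|$, we conclude that \emph{for each $n$ the map $h\mapsto h\mu_n$ is norm continuous on $\cg$}.

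\subsection{Quasi-invariance, ergodicity and factorization}

Let $\{a_i\}_{i\geq1}$ be a dense sequence in $\cg$. We define a probability measure on $\cg_r$:
\[
\nu:=\sum_{i\geq1}2^{-i}a_i\mu_0.
\]

\begin{theorem}\label{Measure}
The measure $\nu$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For each $h\in\cg$ the measure $h\nu$ is equivalent to $\nu$, and $h\mapsto h\nu$ is norm continuous. The support of $\nu$ is all of $\cg_r$.
\item The action of $\cg$ is ergodic: if $\nu(hE\,\triangle\,E)=0$ for all $h\in\cg$, then $\nu(E)\in\{0,1\}$.
\item Let $B_1,\ldots,B_q\subset M$ be disjoint smoothly embedded closed balls. The image of $\nu$ in $\prod_lC(B_l,G)$ is equivalent to the product of its images in the factors.
\end{enumerate}
\end{theorem}

\begin{proof}
First we show that for any $n\geq0$ and any Borel set $E$
\begin{equation}\label{Null}
\nu(E)=0\quad\Longleftrightarrow\quad(h\mu_n)(E)=0\ \text{ for all }h\in\cg.
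\end{equation}
For $n=0$ this follows from norm continuity and density of $\{a_i\}$. In general $(h\mu_0)(E)$ is the mean of $(hg_1\cdots g_n\mu_n)(E)$ over the variables of levels $\leq n$. This is a continuous non-negative function on a cube, and its value at the origin is $(h\mu_n)(E)$. Hence the right hand side of (\ref{Null}) does not depend on $n$.

(a) Equivalence follows from (\ref{Null}). Continuity holds for each term of the series defining $\nu$, and the series converges uniformly in $h$. The support is a non-empty closed set invariant under the dense subgroup $\cg$.

(b) By (\ref{Null}) we have $\mu_n\ll\nu$. So for each $p\in\cg$ the equality $1_E(pg)=1_E(g)$ holds for $\mu_n$-almost all $g$. Taking $p=g_1\cdots g_n$ and using Fubini's theorem, we see that the event $\{g_1g_2\cdots\in E\}$ agrees almost surely with an event depending only on the levels $>n$. By Kolmogorov's zero-one law $\mu_0(E)\in\{0,1\}$. Also $(a_i\mu_0)(E)=\mu_0(E)$ for all $i$.

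(c) Take $n$ s.t.\@ the distances between the balls exceed $2\eps_n$. Each variable of level $>n$ affects at most one ball, so the image of any $h\mu_n$ is the product of its images in the factors. As $G$ is connected, for any $h_1,\ldots,h_q\in\cg$ there is one $h\in\cg$ that agrees with $h_l$ on $B_l$ for all $l$. By (\ref{Null}) and continuity $\nu$ is equivalent to $\sum_i2^{-i}a_i\mu_n$, and every $h\mu_n$ is absolutely continuous with respect to it. Therefore the two measures in question have the same null sets.
\end{proof}

\section{Line bundles and their square integrable sections}\label{SectionSections}

\subsection{The problem of representing transgressed extensions}

Central and non-central extensions can be treated together, if we describe them as central extensions of an action groupoid.

\begin{definition}\label{Anomaly}
{\it An anomaly of order $r$} consists of a non-empty separable metrizable space $Y$ with a continuous action of $\cg_r$, a continuous Hermitian line bundle $\Lambda$ on $\cg_r\times Y$, and a continuous associative unitary product
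\[
\Lambda_{h,gy}\otimes\Lambda_{g,y}\longrightarrow\Lambda_{hg,y}.
\]
We require $\Lambda|_{\{h\}\times Y}$ to be trivializable for each $h\in\cg$.

{\it The extended current group} $\hg$ consists of pairs $(h,u)$, where $h\in\cg$ and $u$ is a continuous section of $\Lambda|_{\{h\}\times Y}$ of length $1$. The product is $(h,u)(h',u')=(hh',\,y\mapsto u(h'y)u'(y))$. We use the $C^\infty$-topology for $h$ and the compact-open topology for $u\colon Y\to\Lambda$.
\end{definition}

The product trivializes $\Lambda$ over $\{1\}\times Y$, so we have an exact sequence
\[
1\longrightarrow C(Y,U(1))\longrightarrow\hg\longrightarrow\cg\longrightarrow1.
\]

\begin{example}\label{Examples}
\begin{enumerate}[label=(\alph*)]
\item {\it Multiplicative gerbes.} Let $M$ be oriented, $d=k-1$. A multiplicative $(k-1)$-gerbe has a class $c\in H^{k+2}(BG,\mathbb Z)$, whose suspension $c'\in H^{k+1}(G,\mathbb Z)$ is primitive. {\it The transgression bundle} $\cl_c$ is the Hermitian line bundle on $\cg_r$ with Chern class $\int_M{\rm ev}^*c'$. Since $c'$ is primitive and $H^{k+1}(M,\mathbb Z)=0$, this class is invariant under translations. So $Y:=\cg_r$ and $\Lambda_{h,g}:=\Hom(\cl_{c,g},\cl_{c,hg})$ define an anomaly. Here $\hg$ is the group of unitary automorphisms of $\cl_c$ that cover left translations by smooth maps.

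\item {\it The Mickelsson--Faddeev group.} We recall the description from \cite{CMM97}, which goes back to Segal. Let $M$ be an odd dimensional spin manifold, and let $Y$ be the space of $C^{r-1}$-connections on the trivial $G$-bundle. The Dirac operator $D_A$, coupled to $A\in Y$ through $\mathbb C^m$, is a bounded perturbation of $D_0$, norm continuous in $A$. For $\alpha\in\mathbb R$ let $Y_\alpha$ be the open set where $\alpha$ is not an eigenvalue. The top exterior powers of the spectral subspaces between $\alpha$ and $\beta$ are $\cg_r$-equivariant line bundles $\Det_{\alpha\beta}$ on $Y_\alpha\cap Y_\beta$, and they form a gerbe. As $Y$ is contractible, there are Hermitian line bundles $\Det_\alpha$ on $Y_\alpha$ with compatible isomorphisms $\Det_\alpha\otimes\Det_{\alpha\beta}\cong\Det_\beta$. Then
\[
\Lambda_{h,A}:=\Hom\big(\Det_\alpha(A),\Det_\alpha(hA)\big)
\]
does not depend on $\alpha$, and it is an anomaly of order $r$. For $d=3$ the group $\hg$ is the Mickelsson--Faddeev group, and the cocycle (\ref{MF}) is computed from this description in \cite{CMM97}. Its kernel consists of all functions of $A$ that are continuous in the $C^{r-1}$-norm. This includes the exponentials of all local functionals of order $<r$, in particular of those appearing in (\ref{MF}).

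\item {\it Central extensions.} If $Y$ is a point, an anomaly is a locally trivial central extension of $\cg_r$ by $U(1)$, and $\hg$ is its restriction to $\cg$.
\end{enumerate}
\end{example}

The problem is {\it to construct continuous unitary representations of $\hg$ on separable Hilbert spaces, faithful ones and irreducible ones, in which the constants $U(1)\subseteq C(Y,U(1))$ act by scalar multiplication}.

\subsection{The representations}

For $y\in Y$ let $\ch_y$ be the space of $\nu$-square integrable sections of the line bundle $g\mapsto\Lambda_{g,y}$ on $\cg_r$. It is a separable Hilbert space, and bounded continuous sections are dense in it. Writing $J_h:=d(h\nu)/d\nu$ we define
\[
\big(\pi_y(h,u)s\big)(g):=J_h(g)^{1/2}\;u(h^{-1}gy)\cdot s(h^{-1}g)\ \in\ \Lambda_{g,y}.
\]

\begin{theorem}\label{Existence}
For any anomaly and any $y\in Y$, $\pi_y$ is a strongly continuous unitary representation of $\hg$, in which $u\in C(Y,U(1))$ acts as multiplication by $g\mapsto u(gy)$. If $y_1,y_2,\ldots$ are points whose $\cg_r$-orbits together are dense in $Y$, then $\bigoplus_i\pi_{y_i}$ is faithful.
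\end{theorem}

\begin{proof}
By Thm.\@ \ref{Measure}(a), the chain rule for densities, and associativity of the product on $\Lambda$, this is a unitary representation. For bounded continuous sections $s,s'$ we have
\[
\langle s',\pi_y(h,u)s\rangle=\int\big\langle s'(hg),\,u(gy)\cdot s(g)\big\rangle\,J_{h^{-1}}(g)^{1/2}\,d\nu(g).
\]
The first factor is bounded, and it is continuous in $(h,u)$ uniformly for $g$ in a compact set. The second factor is a continuous function of $h$ with values in $L^2(\nu)$, by Thm.\@ \ref{Measure}(a). Since $\nu$ is tight, the matrix coefficient is continuous. For unitary operators weak and strong continuity are the same.

Suppose that $\pi_y(h,u)=1$. Conjugating multiplication operators we find that $hg=g$ for almost all $g$, i.e.\@ $h=1$. Then $u(gy)=1$ for almost all $g$. As $\nu$ has full support, $u=1$ on the orbit of $y$. This proves the last claim.
\end{proof}

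\subsection{Irreducibility}

We will show that translations alone recover the position $g$, up to the centre. The mechanism is as follows. At a level $n$ with $v_n\neq0$ the random product is especially free to move at $x_n$ in the direction $v_n$. Seen from the left this direction is $\Ad(g(x_n))v_n$, so the effect of a small left translation depends on $g(x_n)$.

Let $\mathcal R$ be the von Neumann algebra generated by $\pi_y(\hg)$.

\begin{proposition}\label{Detect}
There are $\eta,C_2>0$ s.t.\@ for any $x\in M_0$ and $v,w\in\lie_0$ the algebra $\mathcal R$ contains multiplication by $1_E$, where $E=E(x,v,w)$ is a Borel set with
\[
\big\{g:\ |\Ad(g(x)^{-1})w-\eta v|<\eta\big\}\ \subseteq\ E\ \subseteq\ \big\{g:\ \dist(\Ad(g(x)^{-1})w,\mathbb Rv)\leq3C_2\big\}.
\]
\end{proposition}

\begin{proof}
Denote the set on the left by $O$ and the set on the right by $O'$. We will have $\eta\leq C_2$, so that $O\subseteq O'$. Throughout the proof $n\to\infty$ along the indices with $(x_n,v_n)=(x,v)$. We put
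\[
h_n:=\exp(\delta_n\psi_nw)\in\cg.
\]
These maps tend to $1$ in $\cg_r$.

\smallskip

{\it Step 1: a weak limit.} Passing to a subsequence, we can assume that the unit vectors $J_{h_n}^{1/2}$ converge weakly in $L^2(\nu)$ to some $f\geq0$. Let $\mathcal U$ be a neighbourhood of $1$ in $\cg_r$ that contracts to $1$. By homotopy invariance of line bundles, the unit section of $\Lambda$ over $\{1\}\times Y$ extends to a continuous section of length $1$ over $\mathcal U\times Y$. For large $n$ let $u_n$ be its restriction to $\{h_n\}\times Y$.

If $s$ is a bounded continuous section, then $u_n(h_n^{-1}gy)\cdot s(h_n^{-1}g)\to s(g)$ pointwise and boundedly. Hence the unitary operators $\pi_y(h_n,u_n)$ converge weakly to multiplication by $f$. So $\mathcal R$ contains multiplication by the characteristic function of $\{f>0\}$. It is enough to show that $f=0$ almost everywhere outside $O'$, and $f>0$ almost everywhere on $O$.

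The same argument applies to the trivial line bundle, with the same $f$. Evaluating on the vector $(d\lambda/d\nu)^{1/2}$ we obtain, for each finite measure $\lambda\ll\nu$,
\begin{equation}\label{Affinity}
\int f\,d\lambda=\lim_n\int\sqrt{d(h_n\lambda)\,d\lambda}.
\end{equation}
By definition of $\nu$ we can work with one measure $a\mu_0$, $a\in\cg$, at a time. So let
\[
g:=ag_1g_2\cdots,\qquad p:=ag_1\cdots g_{n-1}.
\]
All estimates below are uniform in the random variables. They hold for $n$ large enough, depending on $a,v,w$.

\smallskip

{\it Step 2: $f$ vanishes outside $O'$.} Let $\gamma$ be a unit speed geodesic starting at $x$. We use the finite difference
\[
D_n(g):=\delta_n^{-1}g(x)^{-1}\sum_{i=0}^{r+1}(-1)^i\binom{r+1}{i}g\big(\gamma(i\eps_n)\big).
\]
Expand $\nabla^{r+1}p$ by the Leibniz rule. Since $\sum_j\|X_j\|_{C^r}$ converges, the terms in which no $g_j$ receives all $r+1$ derivatives have a bounded sum. By (\ref{SizeX})
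\[
\sup|\nabla^{r+1}p|\leq C(a)+C\sum_{j<n}(1+|v_j|)\eps_j^{-1/2}\leq C\eps_n^{-1/2},
\]
where we have used that $v_j=0$ for $n/2<j<n$. Hence the finite difference of $p$ is at most $C\eps_n^{r+1/2}\leq C'\delta_n$. As $v_j=0$ also for $n<j<2n$, we have
\[
\sup\big|g-p\,(1+\delta_ns_n\psi_nv)\big|\leq C\delta_n.
\]
The function $\psi_n$ is $1$ at $x$ and $0$ at the other points $\gamma(i\eps_n)$. Altogether
\begin{equation}\label{Typical}
\dist(D_n(g),\mathbb Rv)\leq|D_n(g)-s_nv|\leq C_2,
\end{equation}
where $C_2$ does not depend on $a,x,v,w$.

Among the points $\gamma(i\eps_n)$ the map $h_ng$ differs from $g$ only at $x$, where it equals $e^{\delta_nw}g(x)$. Therefore
\[
D_n(h_ng)=D_n(g)+\Ad(g(x)^{-1})w+o(1).
\]
If $g\notin O'$, it follows that $\dist(D_n(h_ng),\mathbb Rv)>C_2$. Let $\lambda$ be the restriction of $a\mu_0$ to the complement of $O'$. Comparing with (\ref{Typical}) we see that $h_n\lambda$ and $\lambda$ are mutually singular for large $n$. By (\ref{Affinity}) $\int f\,d\lambda=0$.

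\smallskip

{\it Step 3: $f\geq\frac12$ on $O$.} First we fix the variables of levels $<n$, and suppose that
\begin{equation}\label{GoodHead}
|\Ad(p(x)^{-1})w-\eta v|<2\eta.
\end{equation}
We have $h_np=pe^R$, where $R:=\delta_n\psi_n\Ad(p^{-1})w$. For $j<n$ the map $g_j$ is unitary, so (\ref{SizeX}) gives $\|g_j\|_{\eps_n}\leq1+C(1+j)\delta_j\eps_n/\eps_j$. Since $r\geq1$, the product of these bounds is $1+O(\eps_n)$. Thus $\eps_n^l\sup|\nabla^lp|=O(\eps_n)$ for $1\leq l\leq b$, and consequently
\[
\|R-\delta_n\psi_n\Ad(p(x)^{-1})w\|_{\eps_n}=o(\delta_n).
\]
Put $P:=\eta\delta_n\psi_nv$, and define $\rho$ by $e^Re^{X_n}=e^{X_n+P}e^\rho$. Then $\rho$ is supported in $B(x,\eps_n)$, and (\ref{BCH}), (\ref{GoodHead}) give $\|\rho\|_{\eps_n}\leq C\eta\delta_n$, with $C$ independent of $a,x,v,w,\eta$. By Lemma \ref{Absorption} with $K=1$,
\[
\|e^Re^{X_n}\mu_n-e^{X_n+P}\mu_n\|\leq C_1C\eta.
\]
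Adding $P$ to $X_n$ just shifts $s_n$ by $\eta$. So, averaging over the variables of level $n$, we obtain
\begin{equation}\label{Close}
\|h_np\mu_{n-1}-p\mu_{n-1}\|=\|e^R\mu_{n-1}-\mu_{n-1}\|\leq(C_1C+1)\eta\leq1,
\end{equation}
where the last inequality, together with $\eta\leq C_2$, is our choice of $\eta$.

Now let $F\subseteq O$ be a Borel set, let $\lambda$ be the restriction of $a\mu_0$ to $F$, and let $q_n$ be the conditional probability of $\{g\in F\}$ given the levels $<n$. By martingale convergence the mean $\lambda_n$ of the measures $q_n\cdot p\mu_{n-1}$ tends to $\lambda$ in norm. Since $p(x)\to g(x)$ uniformly, (\ref{GoodHead}) holds wherever $q_n>0$, for large $n$. By (\ref{Close}) $\|h_n\lambda_n-\lambda_n\|\leq\|\lambda\|$, and hence $\limsup_n\|h_n\lambda-\lambda\|\leq\|\lambda\|$. The integral in (\ref{Affinity}) is at least the mass of $\min(h_n\lambda,\lambda)$, which is $\|\lambda\|-\frac12\|h_n\lambda-\lambda\|$. So $\int f\,d\lambda\geq\frac12\|\lambda\|$ for every $F$, and we are done.
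\end{proof}

\begin{theorem}\label{Irreducibility}
Let $M$ be connected and $G$ semisimple. For any anomaly and any $y\in Y$ the representation $\pi_y$ is a direct sum of at most $|Z|$ irreducible representations. In particular it is irreducible if $G$ has trivial centre.
\end{theorem}

\begin{proof}
Suppose that $g,g'\in\cg_r$ belong to exactly the same sets $E(x,v,w)$. Given $x\in M_0$ and $v\in\lie_0$, choose $w\in\lie_0$ with $|\Ad(g(x)^{-1})w-\eta v|<\eta$. Then $g$, and hence $g'$, lies in $E(x,v,w)$. So the automorphism $\Theta:=\Ad(g'(x)^{-1}g(x))$ satisfies
\[
\dist(\Theta v,\mathbb Rv)\leq1+3C_2/\eta.
\]
By density this holds for all $v\neq0$. Rescaling $v$ we see that every vector is an eigenvector of $\Theta$, i.e.\@ $\Theta$ is a scalar. A scalar automorphism of a non-abelian Lie algebra is the identity. As $M_0$ is dense, $M$ is connected and $Z$ is finite, we conclude that $g'\in gZ$.

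By Blackwell's theorem (\cite{Ke95} 14.16), the $\sigma$-algebra generated by countably many Borel subsets of a Polish space contains every Borel set that is a union of its atoms. Hence the sets $E(x,v,w)$ generate all $Z$-invariant Borel sets, and $\mathcal R$ contains multiplication by all bounded Borel functions on $\cg_r/Z$.

We write $\ch_y$ as a direct integral over $\cg_r/Z$ of spaces of dimension $\leq|Z|$. A projection commuting with $\mathcal R$ is then a measurable field of projections. The operator $\pi_y(h,u)$ maps the fibre over $gZ$ isomorphically to the fibre over $hgZ$. So the rank of the field is almost everywhere invariant under each $h\in\cg$, and by Thm.\@ \ref{Measure}(b) it is constant. Therefore there are at most $|Z|$ mutually orthogonal non-zero invariant closed subspaces.
\end{proof}

We collect the consequences for transgression.

\begin{theorem}\label{Main}
\begin{enumerate}[label=(\alph*)]
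\item Let $k\geq2$, let $M$ be a closed oriented $(k-1)$-manifold, and let $c\in H^{k+2}(BG,\mathbb Z)$. The extension $\hg$ of Example \ref{Examples}(a) acts on the separable Hilbert space $L^2(\cg_r,\nu;\cl_c)$ by a faithful, irreducible, strongly continuous unitary representation.
\item The Mickelsson--Faddeev group of Example \ref{Examples}(b) has a faithful, strongly continuous unitary representation on a separable Hilbert space. If $M$ is connected and $G$ is semisimple, this representation is a countable direct sum of irreducible ones.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) This is $\pi_y$ for $y=1\in\cg_r$. There is only one orbit in $Y$, so it is faithful by Thm.\@ \ref{Existence}. The subgroup $C(\cg_r,U(1))$ generates the maximal abelian algebra $L^\infty(\nu)$. A commuting operator is therefore multiplication by an invariant function, which is constant by Thm.\@ \ref{Measure}(b).

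(b) Apply Theorems \ref{Existence} and \ref{Irreducibility} to a dense sequence of connections.
\end{proof}

\begin{remark}
Let $M$ be the union of small spheres around a finite set $S$ of points in an oriented $k$-manifold. Then $\cl_c$ is the external product of the bundles for the individual spheres. Using the product of their measures, we obtain as the space of sections the tensor product over $S$ of the spaces in Thm.\@ \ref{Main}(a). This is factorization for distinct punctures. We do not construct a limit as the punctures collide.
\end{remark}

\section{Energy representations and the Grassmannian}\label{SectionEnergy}

In this section $G$ is semisimple, $\lie$ has an arbitrary invariant inner product, and $N$ is a manifold of dimension $k\geq2$, not necessarily compact.

\subsection{Definition of the representations}

Let $\kappa$ be a continuous density on $N$ with values in positive semi-definite Hermitian forms on $T^*N\otimes\mathbb C$. For an open $U\subseteq N$ let $H(U)$ be the Hilbert space of measurable $\lie\otimes\mathbb C$-valued $1$-forms with $\int_U\kappa(\xi,\xi)<\infty$, modulo forms of norm $0$. Smooth compactly supported forms, which we call {\it test forms}, are dense in it.

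Let $\cf(U):=\bigoplus_n{\rm Sym}^nH(U)$ be the Hilbert Fock space. It is the closed span of the unit vectors
\[
\Omega_\xi:=e^{-\|\xi\|^2/2}\sum_{n\geq0}\frac{\xi^{\otimes n}}{\sqrt{n!}},\qquad\xi\in H(U),
\]
and it carries the unitary Weyl operators $W(\zeta)\Omega_\xi:=e^{-i\,{\rm Im}\langle\zeta,\xi\rangle}\Omega_{\xi+\zeta}$.

\begin{definition}
Let $A$ be a smooth $\lie$-valued $1$-form on $U$, of arbitrary growth. The group $C_c^\infty(U,G)$ acts on $H(U)$ by the affine isometries
\[
g\cdot\xi:=\Ad(g)(A+\xi)-dg\,g^{-1}-A.
\]
{\it The energy representation} is the projective unitary representation on $\cf(U)$ given by $R_A(g):=W(g\cdot0)\circ{\rm Sym}(\Ad(g))$. It maps $\Omega_\xi$ to a multiple of $\Omega_{g\cdot\xi}$.
\end{definition}

\begin{example}
\begin{enumerate}[label=(\alph*)]
\item If $\kappa$ comes from a Riemannian metric and a positive density, $R_A$ is an honest representation. For $A=0$ it is the classical energy representation.
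\item Let $N$ be a Riemann surface and let $\kappa(\xi,\xi)$ be a positive multiple of $|\xi^{0,1}|^2$. Then $\cf(N)$ is the Bargmann space of holomorphic sections of the Chern--Simons line bundle over the space of connections, with its natural action of the gauge group.
\end{enumerate}
\end{example}

\subsection{Irreducibility in dimension two and higher}

\begin{theorem}\label{Energy}
For all $\kappa$, $U$ and $A$ the representation $R_A$ is irreducible. More precisely, a bounded operator that commutes with $R_A(e^X)$ for all $X\in C_c^\infty(U,\lie)$ is a scalar.
\end{theorem}

\begin{proof}
Let $T$ be such an operator, and let $f(\xi):=\langle\Omega_\xi,T\Omega_\xi\rangle$ be its Berezin symbol. This is a smooth function on the real Hilbert space underlying $H:=H(U)$. It determines $T$, because $e^{(\|\xi\|^2+\|\zeta\|^2)/2}\langle\Omega_\xi,T\Omega_\zeta\rangle$ is anti-holomorphic in $\xi$ and holomorphic in $\zeta$. So it is enough to show that $f$ is constant.

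\smallskip

{\it Two identities.} We fix a test form $\xi$, and write $f'$, $f''$ for the real derivatives of $f$ at $\xi$. The function $\zeta\mapsto f(\xi+\zeta)$ is the symbol of $T_\xi:=W(\xi)^*TW(\xi)$. Its quadratic part is therefore
\[
\langle B,\zeta\otimes\zeta\rangle+\langle\zeta\otimes\zeta,B'\rangle+\langle\zeta,L\zeta\rangle,
\]
where $L$ is a bounded operator, and $B,B'\in{\rm Sym}^2H$ are multiples of the two-particle components of $T_\xi^*\Omega_0$, $T_\xi\Omega_0$. In the following combination $L$ cancels:
\begin{equation}\label{HS}
Q(\alpha,\beta):=f''(i\alpha,\beta)+f''(\alpha,i\beta)=4i\langle B,\alpha\otimes\beta\rangle-4i\langle\alpha\otimes\beta,B'\rangle.
\end{equation}

On the other hand $f(e^{tX}\cdot\zeta)=f(\zeta)$ for all $\zeta\in H$. We differentiate in $t$, and then in $\zeta$ at $\xi$ in a direction $\alpha$. Writing $DX:=[X,A+\xi]-dX$ we obtain
\begin{equation}\label{Ward}
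f''(\alpha,DX)+f'([X,\alpha])=0.
\end{equation}

\smallskip

{\it Test functions.} Let $x^1,\ldots,x^k$ be a chart in $U$, let $\chi$ be a real smooth function with compact support in it, and let $e,e'\in\lie$, $1\leq l\leq k$. Choose a real $\phi\in C_c^\infty(\mathbb R^k)$ with $\sum_{z\in\mathbb Z^k}\phi(x-z)^2=1$. For small $\eps>0$ and $z\in\mathbb Z^k$ with $\eps z\in\supp\chi$ we put
\[
\phi_z(x):=\phi(x/\eps-z),\quad X_z:=\chi(\eps z)\phi_z\,e,\quad Y_z:=(x^l-\eps z^l)\phi_z\,e',\quad\alpha_z:=\phi_z\,dx^l\,e'.
\]
Let $\beta_z$ be either $DY_z$ or $i\alpha_z$. We claim that
\begin{equation}\label{WeakNull}
\sum_zQ(DX_z,\beta_z)\longrightarrow0\quad\text{as }\eps\to0.
\end{equation}
Indeed, pointwise $DX_z=O(\eps^{-1})$ and $\beta_z=O(1)$, and the supports have bounded overlap. So the kernel $\sum_zDX_z\otimes\beta_z$ on $U\times U$ is $O(\eps^{-1})$. It is supported within $O(\eps)$ of a compact part of the diagonal, i.e.\@ in a set of volume $O(\eps^k)$. Its squared norm in $H\otimes H$ is thus $O(\eps^{k-2})$, \emph{which is bounded because $k\geq2$}. A bounded family of square integrable kernels, whose supports shrink to a null set, tends to $0$ weakly. Now (\ref{WeakNull}) follows from (\ref{HS}).

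\smallskip

{\it Imaginary directions.} We apply (\ref{Ward}) to $(X,\alpha)=(X_z,iDY_z)$ and $(Y_z,iDX_z)$, and add:
\[
Q(DX_z,DY_z)=-f'\big(i[X_z,DY_z]+i[Y_z,DX_z]\big).
\]
In the bracket the terms containing $d\phi_z$ cancel, leaving
\[
[X_z,DY_z]+[Y_z,DX_z]=-\chi(\eps z)\,\phi_z^2\,dx^l\,[e,e']+O(\eps).
\]
Summing over $z$ and using (\ref{WeakNull}) we obtain $f'(i\chi\,dx^l[e,e'])=0$. Since $[\lie,\lie]=\lie$, the forms $\chi\,dx^l[e,e']$ span all real test forms. Hence $f'(i\alpha)=0$ for every real test form $\alpha$. This holds at each test form $\xi$, and by continuity at each point of $H$. Differentiating, we get $f''(i\alpha,\cdot)=0$.

\smallskip

{\it Real directions.} For a real test form $\alpha$ we now have $Q(i\alpha,\beta)=-f''(\alpha,\beta)$. As $Q$ is symmetric, (\ref{Ward}) becomes
\[
f'([X_z,\alpha_z])=Q(DX_z,i\alpha_z).
\]
Summing over $z$ and using (\ref{WeakNull}) again we obtain $f'(\chi\,dx^l[e,e'])=0$. So $f'=0$ at every test form, and $f$ is constant.
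\end{proof}

\begin{remark}\label{Local}
For open $V\subseteq U$ we have $\cf(U)=\cf(V)\otimes\cf'$, where $\cf'$ is the Fock space of the forms vanishing on $V$. The group $C^\infty_c(V,G)$ acts on the first factor. By Thm.\@ \ref{Energy} it generates the algebra of all bounded operators on $\cf(V)$. So the von Neumann algebras generated by the local current groups are type I factors, and disjoint unions correspond to tensor products.
\end{remark}

\subsection{Points of the Grassmannian}

\begin{proposition}\label{Sectors}
The projective representations $R_A$ and $R_{A'}$ of $C_c^\infty(U,G)$ are unitarily equivalent, if and only if $\int_U\kappa(A-A',A-A')<\infty$.
\end{proposition}

\begin{proof}
Put $a:=A-A'$. If $a\in H(U)$, translation by $a$ intertwines the two affine actions, and $W(a)$ is an equivalence.

Conversely let $T$ be an equivalence, and let $V$ be open and relatively compact in $U$. Then $W(a1_V)$ is an equivalence of the restrictions to $C_c^\infty(V,G)$. So conjugation by $TW(-a1_V)$ multiplies $R_{A'}(g)$ by a continuous character of $g\in C_c^\infty(V,G)$. By the Trotter and commutator formulas this character, as a function of $X$ in $g=e^X$, is additive and kills brackets. Since $C_c^\infty(V,\lie)$ is spanned by brackets, the character is trivial on all $e^X$. By Thm.\@ \ref{Energy} we get $T=W(a1_V)\otimes T'$ in the decomposition of Rem.\@ \ref{Local}, with $T'$ unitary. For test forms $\xi,\xi'$ supported in $V$ this gives
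\[
|\langle\Omega_{\xi'},T\Omega_\xi\rangle|\leq\exp\big(-\tfrac12\|\xi+a1_V-\xi'\|^2\big).
\]
If $a$ has infinite norm, we let $V$ exhaust $U$ and conclude that $T=0$, which is impossible.
\end{proof}

Let $N$ be compact. A point of the Beilinson--Drinfeld Grassmannian of \cite{BK18} over a finite set $S\subset N$ is a principal $G$-bundle on $N$ with a trivialization on $N\setminus S$. In this trivialization a smooth connection on the bundle is a form $A$ on $N\setminus S$. Another choice of connection changes $A$ by a bounded form. So Thm.\@ \ref{Energy} and Prop.\@ \ref{Sectors} give the following.

\begin{theorem}
Each point of the Grassmannian over $S$ determines an equivalence class of irreducible projective unitary representations $R_A$ of $C_c^\infty(N\setminus S,G)$. Two points determine the same class, if and only if the difference of their connection forms is $\kappa$-square integrable near every point of $S$.
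\end{theorem}

\appendix

\section{Local polynomial approximation}

\begin{proof}[Proof of Lemma \ref{Approximation}]
Let $\eps_*$ be smaller than half of the injectivity radius. Choose a maximal $\eps/2$-separated subset of $M$. The closed balls of radius $\eps/2$ around its points cover $M$. Comparing volumes we see that a ball of radius $R\geq\eps$ contains at most $C(R/\eps)^d$ of these points. Normalizing rescaled bump functions we obtain a partition of unity $\{\chi_y\}$, indexed by these points, with $\supp\chi_y\subset B(y,\eps)$ and $\|\chi_y\|_\eps\leq C$.

Let $z_y$ be normal coordinates at $y$. An index $a$ is a triple $(y,\beta,e)$, where $\beta$ is a multi-index with $|\beta|<b$ and $e$ belongs to a fixed basis of $\lie$. Writing $u_e$ for the $e$-component of $u$, we put
\[
y_a:=y,\qquad\varphi_a:=\chi_y\cdot(z_y/\eps)^\beta\,e,\qquad c_a(u):=\frac{\eps^{|\beta|}}{\beta!}\,\partial_{z_y}^\beta u_e(y).
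\]
Properties (a), (b), (c) follow from the bounded overlap of the balls.

We have $u-\Pi_\eps u=\sum_y\chi_y(u-T_yu)$, where $T_yu$ is the Taylor polynomial of degree $b-1$ in the coordinates $z_y$. By Taylor's theorem $|\nabla^l(u-T_yu)|\leq C\eps^{b-l}\|u\|_{C^b}$ on $B(y,\eps)$ for $l\leq b$. Hence $\|u-\Pi_\eps u\|_\eps\leq C\eps^b\|u\|_{C^b}$. Since $\|u\|_{C^b}\leq C(\eps')^{-b}\|u\|_{\eps'}$ for $\eps'\leq1$, this proves (d).
\end{proof}

\begin{thebibliography}{CMM97}

\bibitem[AH78]{AH78} S.~Albeverio, R.~H\o egh-Krohn. {\it The energy representation of Sobolev--Lie groups.} Compositio Math.\@ 36 (1978).

\bibitem[AHT81]{AHT81} S.~Albeverio, R.~H\o egh-Krohn, D.~Testard. {\it Irreducibility and reducibility for the energy representation of the group of mappings of a Riemannian manifold into a compact semisimple Lie group.} J.\@ Funct.\@ Anal.\@ 41 (1981).

\bibitem[Be72]{Be72} F.~A.~Berezin. {\it Covariant and contravariant symbols of operators.} Math.\@ USSR Izv.\@ 6 (1972).

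\bibitem[BK18]{BK18} D.~Borisov, K.~Kremnizer. {\it Beyond perturbation 2: asymptotics and Beilinson--Drinfeld Grassmannians in differential geometry.} arXiv:1803.02982.

\bibitem[CMM97]{CMM97} A.~Carey, J.~Mickelsson, M.~Murray. {\it Index theory, gerbes, and Hamiltonian quantization.} Comm.\@ Math.\@ Phys.\@ 183 (1997).

\bibitem[Dr97]{Dr97} B.~Driver. {\it Integration by parts and quasi-invariance for heat kernel measures on loop groups.} J.\@ Funct.\@ Anal.\@ 149 (1997).

\bibitem[Fa84]{Fa84} L.~D.~Faddeev. {\it Operator anomaly for the Gauss law.} Phys.\@ Lett.\@ B 145 (1984).

\bibitem[GGV77]{GGV77} I.~M.~Gelfand, M.~I.~Graev, A.~M.~Vershik. {\it Representations of the group of smooth mappings of a manifold $X$ into a compact Lie group.} Compositio Math.\@ 35 (1977).

\bibitem[GGV81]{GGV81} I.~M.~Gelfand, M.~I.~Graev, A.~M.~Vershik. {\it Representations of the group of functions taking values in a compact Lie group.} Compositio Math.\@ 42 (1981).

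\bibitem[Is76]{Is76} R.~S.~Ismagilov. {\it On unitary representations of the group $C_0^\infty(X,G)$, $G=SU_2$.} Mat.\@ Sb.\@ 100 (1976).

\bibitem[JN24]{JN24} B.~Janssens, K.-H.~Neeb. {\it Positive energy representations of gauge groups I: Localization.} Mem.\@ Eur.\@ Math.\@ Soc.\@ (2024).

\bibitem[Ke95]{Ke95} A.~Kechris. {\it Classical descriptive set theory.} Springer (1995).

\bibitem[Ko18]{Ko18} A.~Kosyak. {\it Regular, quasi-regular and induced representations of infinite-dimensional groups.} Eur.\@ Math.\@ Soc.\@ (2018).

\bibitem[La05]{La05} T.~A.~Larsson. {\it Why the Mickelsson--Faddeev algebra lacks unitary representations.} Preprint (2005).

\bibitem[MM90]{MM90} M.-P.~Malliavin, P.~Malliavin. {\it Integration on loop groups I. Quasi invariant measures.} J.\@ Funct.\@ Anal.\@ 93 (1990).

\bibitem[Mi85]{Mi85} J.~Mickelsson. {\it Chiral anomalies in even and odd dimensions.} Comm.\@ Math.\@ Phys.\@ 97 (1985).

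\bibitem[Mi89]{Mi89} J.~Mickelsson. {\it Current algebras and groups.} Plenum Press (1989).

\bibitem[Pi89]{Pi89} D.~Pickrell. {\it On the Mickelsson--Faddeev extension and unitary representations.} Comm.\@ Math.\@ Phys.\@ 123 (1989).

\bibitem[PS86]{PS86} A.~Pressley, G.~Segal. {\it Loop groups.} Oxford University Press (1986).

\bibitem[Sh97]{Sh97} E.~T.~Shavgulidze. {\it Quasi-invariant measures on groups of diffeomorphisms.} Proc.\@ Steklov Inst.\@ Math.\@ 217 (1997).

\bibitem[Shi05]{Shi05} Y.~Shimada. {\it On irreducibility of the energy representation of the gauge group and the white noise distribution theory.} Infin.\@ Dimens.\@ Anal.\@ Quantum Probab.\@ Relat.\@ Top.\@ 8 (2005).

\bibitem[Wa87]{Wa87} N.~Wallach. {\it On the irreducibility and inequivalence of unitary representations of gauge groups.} Compositio Math.\@ 64 (1987).

\end{thebibliography}

\end{document}
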